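\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}

\title[Instantaneously complete Ricci flow]{Instantaneously complete Ricci flow on manifolds with boundary in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Ricci flows in every dimension that start from an incomplete metric and are complete at each positive time. The initial datum is an arbitrary smooth metric on a compact manifold from which the boundary and a closed submanifold of codimension two have been removed. The boundary becomes an asymptotically hyperbolic end, the submanifold becomes a cusp, and the curvature is bounded by $K/t$. For such data this extends the existence theorem of Giesen and Topping, on a short time interval, from surfaces to all dimensions. We also show that Topping's uniqueness theorem does not extend: in dimension at least three, every metric on a compact manifold with nonempty boundary starts uncountably many non-isometric flows of this kind.
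\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Ricci flow $\partial_tg=-2\Ric(g)$ with an incomplete initial metric. Hamilton \cite{Ham} proved short-time existence and uniqueness on closed manifolds. For complete manifolds of bounded curvature, existence is due to Shi \cite{Shi} and uniqueness to Chen and Zhu \cite{CZ}. More recently Lee \cite{Lee} proved uniqueness among complete flows with $|\Rm|\le K/t$, and Huang and Peng \cite{HP} removed the curvature bound on the flow for a class of initial data. In all of these results the initial metric is complete.

The simplest incomplete manifold is the interior of a compact manifold with boundary. One way to evolve it is to impose boundary conditions, as in the work of Shen \cite{Sh}, Pulemotov \cite{Pul} and Gianniotis \cite{Gian}. Chow \cite{Chow} showed that the initial metric need not be compatible with such a condition: from any metric he produced a flow whose boundary is totally geodesic as soon as $t>0$. Topping \cite{Top10} proposed another way, in which there is no boundary condition at all. A Ricci flow $g(t)$, smooth for $t\in[0,T]$, is \emph{instantaneously complete} if $g(t)$ is complete for every $t>0$. Giesen and Topping \cite{GT} proved that every Riemannian surface starts such a flow, and Topping \cite{Top15} proved that it is unique. See \cite{ICM} for a survey.

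This raises the problem of whether instantaneously complete Ricci flows exist, and are unique, in higher dimensions. The corresponding problem has been studied for the Yamabe flow by Schulz \cite{Sch1,Sch2}, and for the K\"ahler-Ricci and Chern-Ricci flows by Ge, Lin and Shen \cite{GLS} and by Huang, Lee and Tam \cite{HLT}. As on surfaces, these flows reduce to one scalar equation with a comparison principle. The Ricci flow of a general metric admits no such reduction. The local flows of Hochard \cite{Hoc} and of Simon and Topping \cite{ST} need not have complete time slices, and the flows of Bahuaud \cite{Bah} start from metrics that are already asymptotically hyperbolic. We know of no existence result that covers a general smooth bounded domain in $\R^3$, or the complement of a general knot in the round three-sphere.

Our first result covers both examples. Let $(M,g_0)$ be a compact smooth Riemannian manifold of dimension $n\ge2$ with boundary $\Sigma$, and let $N\subset M\setminus\Sigma$ be a compact submanifold without boundary of codimension two. Either $\Sigma$ or $N$ may be empty. We put $M^\circ=M\setminus(\Sigma\cup N)$.

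\begin{mtheorem}\label{m1}
There exist $T>0$, $K<\infty$ and a Ricci flow $g(t)$, smooth on $M^\circ\times[0,T]$, such that $g(0)=g_0$ and, for each $t\in(0,T]$, the metric $g(t)$ is complete with
\[|\Rm(g(t))|\le K/t.\]
If $\Sigma$ is empty, then $g(t)$ has finite volume.
\end{mtheorem}

No assumption is made on the curvature of $g_0$ or on the second fundamental forms of $\Sigma$ and $N$. The complement of a closed hypersurface is included, by cutting along it. The new end at $\Sigma$ can be described precisely. Let $x$ be the $g_0$-distance to $\Sigma\cup N$, and let $\gamma$ be the metric that $g_0$ induces on $\Sigma$.

\begin{mtheorem}\label{m2}
The flow in Main Theorem \ref{m1} can be chosen so that the following holds for each $t\in(0,T]$. The sectional curvatures of $g(t)$ tend to $-\frac1{2(n-1)t}$ at $\Sigma$, and $x^2g(t)$ extends continuously to $\Sigma$ with boundary value
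\[t\,\big(2(n-1)\,dx^2+c_n\gamma\big),\]
where $c_n>0$ depends only on $n$. In particular the conformal infinity of $g(t)$ at $\Sigma$ is the conformal class of $\gamma$.
\end{mtheorem}

The hyperbolic end is not the only possible one. The others that we construct are indexed by the following data.

\begin{definition}\label{adm}
A smooth field $\omega$ of $\gamma$-symmetric endomorphisms of $T\Sigma$ is \emph{admissible} if its eigenvalues $\omega_1\le\dots\le\omega_{n-1}$ satisfy, at every point,
\[\sum_i\omega_i^2=1,\qquad 0<\omega_{n-1}<2\omega_1.\]
\end{definition}

\begin{mtheorem}\label{m3}
For each admissible $\omega$ there is a flow as in Main Theorem \ref{m1} with the following property. If $t>0$ and $p\to y\in\Sigma$, then the eigenvalues of the curvature operator of $g(t)$ at $p$ converge to the numbers
\[-\frac{\omega_i(y)\,\omega_j(y)}{2t},\qquad 1\le i\le j\le n-1.\]
In particular the scalar curvature converges to $-\big(1+(\tr\omega(y))^2\big)/2t$.
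\end{mtheorem}

When $n=2$ the only admissible field is $\omega=1$, in agreement with Topping's uniqueness theorem. When $n\ge3$ there is an infinite-dimensional family, and uniqueness fails for every initial metric.

\begin{mtheorem}\label{m4}
Let $n\ge3$, $\Sigma\ne\emptyset$ and $N=\emptyset$. For every $g_0$ there are $T>0$ and uncountably many instantaneously complete Ricci flows on $M^\circ\times[0,T]$ with initial metric $g_0$, each satisfying a bound $|\Rm|\le K/t$, no two of which are isometric at any positive time.
\end{mtheorem}

So in Lee's theorem the completeness of the initial metric cannot be replaced by instantaneous completeness. We do not determine whether the flow of Main Theorem \ref{m2} is the only asymptotically hyperbolic one, and we do not treat submanifolds of codimension three or more.

The framework of the proof is taken from Chow \cite{Chow}. The behavior at the boundary is allowed to change at once, and the problem is treated as one with singular initial data on a manifold without boundary. The Ricci-DeTurck equation is solved by a contraction in H\"older spaces weighted by powers of $t$. The gauge is then removed all the way down to $t=0$, because the gradient of the DeTurck vector field is integrable in time. In \cite{Chow} the flow looks flat at scale $\sqrt t$. Here it looks like an expanding soliton in a layer of width $\sqrt t$, and the curvature of this soliton is not a small perturbation. The main point is that the linearized equation on the soliton can be solved at every order $t^{j/2}$, $j\ge1$, for tensors that are constant along $\Sigma$ or $N$. This produces approximate solutions of arbitrarily high order, and for those the contraction needs no stability assumption.

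Expanding solitons were glued into singular initial data by Gianniotis and Schulze \cite{GS} and by Lavoyer \cite{Lav}, under positive curvature assumptions. The scheme of first building a formal solution and then correcting it is that of Graham and Lee \cite{GL} for Einstein metrics and of Lira, Mazzeo, Pluda and S\'aez \cite{LMPS} for networks. We claim no novelty for the model solitons. The two-dimensional ones are known \cite{BM,PT}, related cohomogeneity one solitons were studied by Thompson \cite{Tho}, and the homogeneous geometries at infinity in Main Theorem \ref{m3} are among those of Lauret \cite{Lau}.

Section 3 treats the models and their linearized equations. In Section 4 we construct the approximate solutions, and in Section 5 we correct them to a Ricci flow. The Main Theorems are proved in Section 6.

\section{Definition and Notation}

We fix an admissible $\omega$ and write $m=n-1$ and $\tau=\sqrt t$. The letter $K$ denotes constants that do not depend on the point, on the time, or on the length $T$ of the time interval. We fix a smooth function $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.

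Let $S$ be the unit normal circle bundle of $N$, with angular variable $\vartheta$ and connection form $\eta$, and put $Y=\Sigma\sqcup S$. For small $x_0>0$ the normal exponential map identifies $\{0<x\le4x_0\}$ with the collar $(0,4x_0]\times Y$. We refer to its two parts as \emph{over $\Sigma$} and \emph{over $S$}. On the collar we use local coframes $\bar\theta^\mu$ with $\bar\theta^0=dx$, chosen as follows.
\begin{itemize}
\item Over $\Sigma$, the forms $\bar\theta^i$, $i\ge1$, are an orthonormal coframe of $(\Sigma,\gamma)$, with dual frame $\bar e_i$.
\item Over $S$, $\bar\theta^1=x\eta$, and the forms $\bar\theta^i$, $i\ge2$, are an orthonormal coframe of $N$. The fields $\bar e_i$ are the horizontal lifts of the dual frame.
\end{itemize}
Finitely many such coframes cover the collar, and our constructions are equivariant under a change of coframe.

Extend $g_0$ to a smooth metric on the double of $M$, and let $\bar g(t)$, $t\in[0,T_0]$, be the Ricci flow of this closed manifold. On the collar write $\bar g=\bar G_{\mu\nu}\bar\theta^\mu\bar\theta^\nu$. The matrix $\bar G$ is smooth and positive definite on $[0,4x_0]\times Y\times[0,T_0]$, and $\bar G=I$ where $x=t=0$.

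Given metrics $\hat g$ and $g=\hat g+h$, the DeTurck vector field is $W^k=g^{ij}(\Gamma(g)_{ij}^k-\Gamma(\hat g)_{ij}^k)$. By \cite[Lemma 2.1]{Shi},
\begin{equation}\label{deturck}
-2\Ric(g)+\mathcal L_Wg=-2\Ric(\hat g)+\Delta_Lh+\cQ(h).
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian of $\hat g$, and $\cQ(h)$ is a sum of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm(\hat g)*h*h$, with coefficients that are smooth functions of $h$. The second order part of \eqref{deturck} is $g^{ij}\nabla_i\nabla_jh$.

Near $\Sigma\cup N$ we shall replace $x$ by a stretched variable $r\in\R$. Put
\[\Omega=\{(r,y,\tau)\in\R\times Y\times[0,\tau_0]:\ \tau r\le4x_0\},\]
where $\tau_0>0$ will be decreased finitely many times. A function \emph{decays exponentially} at an end of the $r$-axis if, for some $\delta>0$, it and each of its derivatives in $(r,y,\tau)$ are $O(e^{-\delta|r|})$ there.

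\begin{definition}
Let $\cB$ be the space of smooth functions $f$ on $\Omega$ such that:
\begin{itemize}
\item[(i)] $f$ and each of its derivatives grow at most polynomially in $|r|$;
\item[(ii)] over $S$ and for $r\le0$, $f$ and each of its derivatives are bounded, while $\partial_\vartheta f$ and each of its derivatives are $O(e^{Ar})$ for every $A>0$.
\end{itemize}
Let $\cI$ consist of those $f\in\cB$ that decay exponentially as $r\to+\infty$ and, over $\Sigma$, also as $r\to-\infty$. The same symbols are used for matrix-valued functions.
\end{definition}

Then $\cB$ is an algebra and $\cI$ is an ideal in it. The inverse of a uniformly positive definite matrix in $\cB$ lies in $\cB$. By Taylor's formula, an element of $\cI$ that vanishes at $\tau=0$ lies in $\tau\cI$.

\section{Model Solutions and their Linearized Equations}

Each model comes with a positive function $v(r)$ that is bounded for $r\le0$ and such that $v-r/2$ decays exponentially as $r\to+\infty$. Given $v$, define $s$ by
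\begin{equation}\label{s}
\partial_r\log s=\frac1{2v},\qquad \lim_{r\to+\infty}\frac sr=1.
\end{equation}
Then $s:\R\to(0,\infty)$ is a diffeomorphism, and $s-r$ decays exponentially as $r\to+\infty$. For $t>0$ we define $r$ by $x=\tau s(r)$. The symbol $\partial_t$ always means the derivative at fixed $x$, so that
\begin{equation}\label{Dt}
D_t:=t\,\partial_t=\frac\tau2\,\partial_\tau-v\,\partial_r .
\end{equation}

\subsection{The model at the boundary}

\begin{lemma}\label{ode}
The system $\kappa'=-\xi\kappa$, $\xi'=\frac12-\kappa^2$ has a solution on $\R$ with $0<\kappa<1/\sqrt2$ and $\xi>0$ such that:
\begin{itemize}
\item[(1)] $\xi$ and $\kappa-1/\sqrt2$ decay exponentially as $r\to-\infty$;
\item[(2)] $\kappa$ and $\xi-r/2$ decay exponentially as $r\to+\infty$;
\item[(3)] $\lambda:=\sup2\xi\kappa<\frac12$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $p>0$ solve $p'=\sqrt{2(p-1+e^{-p})}$. The right side is smooth up to $p=0$, where it equals $p+O(p^2)$, and it grows like $\sqrt{2p}$. So $p$ is defined on $\R$, decays exponentially at $-\infty$, and grows quadratically at $+\infty$. The functions $\kappa=e^{-p/2}/\sqrt2$ and $\xi=p'/2$ solve the system and satisfy (1). Since $(\xi-r/2)'=-\kappa^2$, they satisfy (2) after a translation of $r$.

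The function $4\xi^2\kappa^2=(p-1+e^{-p})e^{-p}$ tends to zero at both ends. At its maximum $1-e^{-p}=p-1+e^{-p}$, so the maximum value is $(1-e^{-p})e^{-p}\le\frac14$. Equality would force $p=\log2$, which is not a critical point. This proves (3).
\end{proof}

In this subsection $\omega=\operatorname{diag}(\omega_1,\dots,\omega_m)$ is a constant matrix as in Definition \ref{adm}. Put
\[\phi(r)=\int_r^\infty\kappa,\qquad v=\xi+\kappa\tr\omega,\qquad k_i=\kappa\omega_i.\]
Note that $\inf v>0$ and $\sum k_i^2=\kappa^2$. On the half-space $\{x>0\}\times\R^m$ consider the metrics $\sum_\mu(\theta^\mu)^2$, where
\[\theta^0=\tau\,dr,\qquad\theta^i=e^{\omega_i\phi}dy^i.\]
Their curvature operator is diagonal in this coframe. Its eigenvalues, multiplied by $t$, are
\begin{equation}\label{curv}
K_{0i}=-\xi k_i-k_i^2,\qquad K_{ij}=-k_ik_j\quad(i\neq j).
\end{equation}
Hence $t\Ric_{00}=-\xi\kappa\tr\omega-\kappa^2=v'-\frac12$ and $t\Ric_{ii}=-vk_i$. By \eqref{Dt}, $t\partial_t\theta^0=(\frac12-v')\theta^0$ and $t\partial_t\theta^i=vk_i\theta^i$. Therefore
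\begin{equation}\label{uhl}
\partial_t\theta^\mu=-\Ric^\mu_\nu\,\theta^\nu,
\end{equation}
and the model is a Ricci flow.

Let $u=(u_{\mu\nu})$ be a symmetric matrix depending only on $r$. By \eqref{uhl}, the Ricci terms of $\Delta_L$ cancel against the time derivative of the coframe, and we obtain
\begin{equation}\label{lin}
t(\partial_t-\Delta_L)\big(\tau^ju_{\mu\nu}\theta^\mu\theta^\nu\big)=\tau^j\big((\tfrac j2-L)u\big)_{\mu\nu}\theta^\mu\theta^\nu
\end{equation}
with
\[Lu=u''+\xi u'+Vu,\qquad Vu=\sum_i\Gamma_i^2u+2\mathring R(u).\]
Here we used $v-\sum k_i=\xi$. The connection matrix $\Gamma_i$ is $k_i$ times the infinitesimal rotation of the $(0,i)$-plane, acting on symmetric matrices, and
\[\langle\mathring R(u),u\rangle=\sum_{\mu\ne\nu}K_{\mu\nu}(u_{\mu\mu}u_{\nu\nu}-u_{\mu\nu}^2).\]

\begin{lemma}\label{pot}
We have $\langle Vu,u\rangle\le\lambda|u|^2$.
\end{lemma}

\begin{proof}
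Each $\Gamma_i$ is skew, and
\[|\Gamma_iu|^2=k_i^2\Big(8u_{0i}^2+2(u_{ii}-u_{00})^2+2\sum_{j\ne i}(u_{ij}^2+u_{0j}^2)\Big).\]
Put $P=\sum k_iu_{ii}$. Using \eqref{curv}, we find
\begin{align*}
\langle Vu,u\rangle={}&-2\kappa^2u_{00}^2-2P^2-4\xi u_{00}P\\
&+\sum_i(4\xi k_i-2k_i^2-2\kappa^2)u_{0i}^2-\sum_{i\ne j}(k_i-k_j)^2u_{ij}^2 .
\end{align*}
Since $P^2\le\kappa^2\sum u_{ii}^2$ and $k_i\le\kappa$, this is at most
\[2\xi\kappa\Big(u_{00}^2+\sum_iu_{ii}^2+2\sum_iu_{0i}^2\Big)\le\lambda|u|^2.\qedhere\]
\end{proof}

For a variable $\omega$, we let $v$, $s$ and $V$ depend on $y\in\Sigma$ through $\omega(y)$. In a smooth frame, which need not diagonalize $\omega$, the entries of $V$ are polynomials in the entries of $\kappa\omega$ and $\xi\kappa\omega$. So $V$ is smooth with bounded derivatives.

\subsection{The model in codimension two}

For $a>0$ define $b=b(a)\in(0,1)$ by $-b-\log(1-b)=a^2/4$. The power series of the left side gives
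\begin{equation}\label{ab}
2b^2\le a^2\le\frac{2b^2}{1-b},
\end{equation}
and shows that $b/a$ is smooth and positive up to $a=0$. Let $a(r)$ solve $a'=b(a)$. Then $a''=b'=\frac a2(1-b)$. The function $a$ is defined on $\R$ and is comparable to $e^{r/\sqrt2}$ as $r\to-\infty$. Since $1-b\le e^{-a^2/4}$, after a translation $a-r$ decays exponentially as $r\to+\infty$.

Put $v=a/2$. On $(\R^2\setminus\{0\})\times\R^{n-2}$ consider the metrics $\sum_\mu(\theta^\mu)^2$, where
\[\theta^0=\tau\,dr,\qquad\theta^1=\tau a\,d\vartheta,\qquad\theta^i=dy^i\quad(i\ge2).\]
The first factor has Gauss curvature $-(1-b)/2t$, and $t\partial_t\theta^\mu=\frac{1-b}2\theta^\mu$ for $\mu=0,1$. So \eqref{uhl} holds and this model is a Ricci flow as well. For $u=u(r,\vartheta)$ we again have \eqref{lin}, now with
\[Lu=u''+\Big(\frac ba+\frac a2\Big)u'+\frac1{a^2}(\partial_\vartheta+b\mathcal J)^2u+2\mathring R(u),\]
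where $\mathcal J$ is the infinitesimal rotation of the $(0,1)$-plane.

The eigenvalues of $\mathcal J$ on symmetric matrices are $\sqrt{-1}\,q$ with $q\in\{0,\pm1,\pm2\}$. The values $q=\pm2$ belong to the traceless part of the upper $2\times2$ block. The operator $2\mathring R$ equals $1-b$ on that part, $-(1-b)$ on the trace of the block, and zero on the remaining components. On the $\ell$-th Fourier mode in $\vartheta$, $L$ therefore splits into scalar operators
\begin{equation}\label{mode}
u''+\Big(\frac ba+\frac a2\Big)u'+V_\ell u,\qquad V_\ell=\epsilon(1-b)-\frac{(\ell+qb)^2}{a^2},
\end{equation}
where $\epsilon=1$ if $|q|=2$, and $\epsilon\in\{0,-1\}$ otherwise.

\begin{lemma}\label{cusp}
We have $V_0\le0$. For every $\ell$, the operators \eqref{mode} satisfy
\[(\tfrac12-L)a^{-1/2}\ge\tfrac1{40}a^{-1/2}.\]
\end{lemma}

\begin{proof}
We first show that $V_0\le0$ and $V_\ell\le3/5$. Only the case $|q|=2$ needs an argument. By \eqref{ab}, $4b^2/a^2\ge2(1-b)$, so $V_0\le0$. If $b\ge2/5$, then $V_\ell\le1-b\le3/5$. If $b\le2/5$ and $\ell\neq0$, then $|\ell+qb|\ge1-2b$, and \eqref{ab} gives
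\[V_\ell\le(1-b)\Big(1-\frac{(1-2b)^2}{2b^2}\Big).\]
The right side is at most $\frac12$ for $b\le\frac13$, and at most $\frac23\cdot\frac78<\frac35$ for $\frac13\le b\le\frac25$. Finally, a direct computation and \eqref{ab} give
\[a^{1/2}L\,a^{-1/2}=-\frac14+\frac{b^2}{4a^2}+V_\ell\le-\frac18+\frac35=\frac12-\frac1{40}.\qedhere\]
\end{proof}

\subsection{Solvability of the linearized equations}

\begin{theorem}\label{solve}
Let $j\ge1$, and let $f\in\cI$ be a symmetric matrix function independent of $\tau$. Then there is a unique $u\in\cI$, independent of $\tau$, with $(\frac j2-L)u=f$.
\end{theorem}

\begin{proof}
We work in one of the local coframes. By uniqueness, the local solutions will fit together.

\smallskip\noindent\underline{Step 1}: over $\Sigma$. By Lemma \ref{pot}, a solution satisfies
\[|u|''+\xi|u|'\ge(\tfrac12-\lambda)|u|-|f|\]
wherever $u\ne0$. Evaluating at a maximum of $|u|$ gives uniqueness in $\cI$, and also for the Dirichlet problem on $[-R,R]$. The Dirichlet problem with zero boundary values therefore has a solution $u^R$, which is smooth in $y$.

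Let $B=1/\cosh(\delta r)$. The function $\xi$ is positive and increasing, $\log B$ is concave, and $B'\le0$ for $r\ge0$. Hence $B''+\xi B'\le(\delta^2+\delta\xi(0))B$. Choose $\delta>0$ so small that $\lambda+\delta^2+\delta\xi(0)<\frac12$ and that $f$ and its derivatives are $O(B)$. At a maximum of $|u^R|/B$ we obtain
\[\sup|u^R|/B\le K\sup|f|/B,\]
with $K$ independent of $R$. A derivative of $u^R$ in $y$ solves the same Dirichlet problem. Its right side consists of a derivative of $f$ and bounded multiples of lower $y$-derivatives of $u^R$. By induction all $y$-derivatives of $u^R$ are $O(B)$, uniformly in $R$. The equation bounds the $r$-derivatives, with a loss of powers of $1+|r|$. A subsequential limit as $R\to\infty$ is a solution in $\cI$.

\smallskip\noindent\underline{Step 2}: over $S$. We solve the equation for each scalar operator \eqref{mode}, taking real and imaginary parts. By Lemma \ref{cusp} there is a positive strict supersolution, so the comparison principle holds on compact intervals. It also gives uniqueness, because $a^{1/2}u\to0$ at both ends when $u\in\cI$.

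Let $u^R_\ell$ solve the Dirichlet problem on $[-R,R]$ with zero boundary values. Comparison with a constant bounds $u_0^R$. For $\ell\ne0$, comparison with $a^{-1/2}$ gives $|u^R_\ell|\le40\,a^{-1/2}\sup a^{1/2}|f_\ell|$. We improve these bounds on the two ends. For $\delta\le\frac12$ and large $r$ we have $V_\ell\le\frac18$, so $(\frac j2-L)e^{-\delta r}\ge\frac18e^{-\delta r}$. For $\ell\ne0$ we have $V_\ell\to-\infty$ as $r\to-\infty$, uniformly in $\ell$. So for every $A$ we have $(\frac j2-L)e^{Ar}\ge e^{Ar}$ when $r$ is sufficiently negative. Comparison on the ends shows that $u_\ell^R=O(e^{-\delta r})$ for $r\ge0$, and that $u^R_\ell=O(e^{Ar})$ for $r\le0$ and $\ell\ne0$. The constants are independent of $R$ and $\ell$, apart from a factor given by the corresponding weighted norm of $f_\ell$.

These weighted norms decrease faster than any power of $|\ell|$, because $f\in\cI$. Derivatives along $N$ commute with $L$. The equation bounds the $r$-derivatives. The loss consists of powers of $1+|\ell|$, powers of $1+r$ when $r\ge0$, and powers of $a^{-1}$ when $r\le0$ and $\ell\ne0$, and all of these are absorbed. Letting $R\to\infty$ and summing over $\ell$ gives $u\in\cI$.
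\end{proof}

\section{Construction of an Approximate Solution}

\subsection{The background metric}

On the collar define $r$ by $x=\tau s(r,y)$. If $\tau_0$ is small, the points with $x\le3x_0$ and $0<\tau\le\tau_0$ correspond to points of $\Omega$. On each time slice we use the coframe
\begin{align*}
&\theta^0=\tau\,dr,\qquad\theta^i=(e^{\phi\omega})^i_j\,\bar\theta^j&&\text{over }\Sigma,\\
&\theta^0=\tau\,dr,\qquad\theta^1=\tau a\,\eta,\qquad\theta^i=\bar\theta^i&&\text{over }S.
\end{align*}
Let $e_\mu$ be the dual frame and put $D_\mu=\tau e_\mu$. In the coordinates $(r,y)$ we have $D_0=\partial_r$. Over $\Sigma$, $D_i=\tau(e^{-\phi\omega})_i^j\bar e_j$. Over $S$, $D_1=a^{-1}\partial_\vartheta$ and $D_i=\tau\bar e_i$.

Over $\Sigma$ we compute
\begin{equation}\label{str1}
\begin{aligned}
&[D_0,D_i]=\kappa\omega_i^jD_j,&&[D_i,D_j]=\tau c_{ij}^lD_l,\\
&t\partial_t\theta^0=(\tfrac12-v')\theta^0-(D_iv)\theta^i,\quad&&t\partial_t\theta^i=v\kappa\,\omega^i_j\theta^j,
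\end{aligned}
\end{equation}
where the $c_{ij}^l$ are independent of $\tau$. Over $S$, with $\bar c_{ij}^l$ and $F_{ij}$ smooth functions on $N$, the nonzero brackets and time derivatives are
\begin{equation}\label{str2}
\begin{aligned}
&[D_0,D_1]=-\tfrac baD_1,\qquad[D_i,D_j]=\tau\bar c_{ij}^lD_l+\tau^2aF_{ij}D_1,\\
&t\partial_t\theta^\mu=\tfrac{1-b}2\theta^\mu\quad(\mu=0,1).
\end{aligned}
\end{equation}
We call the coefficients in \eqref{str1} and \eqref{str2} the \emph{structure functions}. Define
\begin{equation}\label{G}
G=I+\chi(r)\big(\bar G(\tau r,y,\tau^2)-I\big),\qquad\hat g=G_{\mu\nu}\theta^\mu\theta^\nu .
\end{equation}
The matrix $G$ is uniformly positive definite, and it equals $I$ where $r\le0$ or $\tau=0$.

\begin{lemma}\label{frames}\
\begin{itemize}
\item[(1)] Over $\Sigma$, the functions $e^{-\phi\omega}$ and $c_{ij}^l$ decay exponentially as $r\to-\infty$.
\item[(2)] The operators $D_\mu$ and $D_t$ preserve $\cB$ and each space $\tau^j\cI$.
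\item[(3)] The matrix $G$ and the structure functions lie in $\cB$. They are bounded on $\Omega$, together with all their iterated derivatives by $D_\mu$ and $D_t$.
\end{itemize}
\end{lemma}

\begin{proof}
By Duhamel's formula, the derivatives of order $k$ of $e^{-\phi\omega}$ and $e^{\phi\omega}$ are bounded by $K(1+\phi)^ke^{-\omega_1\phi}$ and $K(1+\phi)^ke^{\omega_m\phi}$ respectively. Each term of $c_{ij}^l$ contains one factor $e^{\phi\omega}$ and two factors $e^{-\phi\omega}$, one of which may be differentiated. So each derivative of $c_{ij}^l$ is bounded by a power of $1+\phi$ times $e^{(\omega_m-2\omega_1)\phi}$. Since $\phi=|r|/\sqrt2+O(1)$ as $r\to-\infty$, and $\omega_m<2\omega_1$ on the compact manifold $\Sigma$, this proves (1).

Statement (2) follows from the formulas for $D_\mu$ and $D_t$. For $D_1=a^{-1}\partial_\vartheta$ over $S$ we use condition (ii) in the definition of $\cB$.

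For $r\le1$, statement (3) follows from (1) and the smoothness of $b/a$ at $a=0$. For $r\ge1$, the only unbounded coefficient in the operators is $v$, and
\[D_t=\big(\tfrac\tau2\partial_\tau-\tfrac r2\partial_r\big)+\big(\tfrac r2-v\big)\partial_r.\]
The first term is $t\partial_t$ at fixed $\tau r$, and the coefficient of the second decays exponentially. Since $\bar G$ is smooth and $\tau r$ is bounded on $\Omega\cap\{r\ge1\}$, the remaining bounds follow.
\end{proof}

\subsection{Improvement of the error}

We identify a symmetric matrix $h\in\tau\cI$ with the tensor $h_{\mu\nu}\theta^\mu\theta^\nu$. For $g=\hat g+h$, let $\cE(h)$ be the matrix of components of
\[t\,\big(\partial_tg+2\Ric(g)-\mathcal L_Wg\big),\]
where $W$ is the DeTurck vector field of $g$ with respect to $\hat g$. This makes sense when $\tau_0$ is small. By Koszul's formula, $\cE(h)$ is a universal polynomial in $G^{-1}$, $(G+h)^{-1}$, and in $G$, $h$, the structure functions and their derivatives by $D_\mu$ and $D_t$. In particular $\cE(h)\in\cB$.

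\begin{lemma}\label{error}\
\begin{itemize}
\item[(1)] $\cE(0)\in\tau\cI$.
\item[(2)] If $h\in\tau\cI$, $j\ge1$, and $u\in\cI$ is independent of $\tau$, then
\[\cE(h+\tau^ju)-\cE(h)-\tau^j(\tfrac j2-L)u\in\tau^{j+1}\cI.\]
\end{itemize}
\end{lemma}

\begin{proof}
At $\tau=0$ we have $G=I$, the derivatives $D_i$ along $\Sigma$ or $N$ vanish, and the structure functions are those of the model, with $\omega$ frozen at $y$. The model is a Ricci flow, so $\cE(0)$ vanishes at $\tau=0$. For (1) it remains to check the decay.

For $r\ge1$, replace $(\kappa,\phi,v)$ by $(0,0,r/2)$ over $\Sigma$, and $(a,b,v)$ by $(r,1,r/2)$ over $S$. This changes the operators and the structure functions by exponentially decaying terms. After the replacement, the polynomial $\cE(0)$ is the expression of $t(\partial_t\bar g+2\Ric(\bar g))$ in the coordinate $x=\tau r$, which is zero. So $\cE(0)$ decays exponentially as $r\to+\infty$.

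Over $\Sigma$ and for $r\le0$ we have $G=I$. Every term of $\cE(0)$ that is absent from the frozen model contains a function $c_{ij}^l$ or a derivative $D_i$. By Lemma \ref{frames}(1) these terms decay exponentially. This proves (1).

For (2), write $\cE(h+\tau^ju)-\cE(h)$ as the integral of the linearization of $\cE$ along the segment from $h$ to $h+\tau^ju$. We have $D_\mu\tau^j=0$ and $D_t\tau^j=\frac j2\tau^j$. So the result is $\tau^j$ times a combination, with coefficients in $\cB$, of $u$ and its derivatives by $D_\mu$ and $D_t$. This combination lies in $\cI$. At $\tau=0$ it is computed by linearizing at the model, and by \eqref{deturck} and \eqref{lin} it equals $(\frac j2-L)u$.
\end{proof}

Suppose that $h\in\tau\cI$ and $\cE(h)\in\tau^j\cI$. By Theorem \ref{solve} there is $u_j$ with $(\frac j2-L)u_j=-\tau^{-j}\cE(h)|_{\tau=0}$, and then $\cE(h+\tau^ju_j)\in\tau^{j+1}\cI$. Starting from $h=0$, we obtain for every $J$ a tensor
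\begin{equation}\label{hJ}
h_J=\sum_{j=1}^J\tau^ju_j\in\tau\cI\qquad\text{with}\qquad\cE(h_J)\in\tau^{J+1}\cI .
\end{equation}

\subsection{Extension to the whole manifold}

Let $\zeta=1-\chi(x/x_0-1)$, which equals $1$ for $x\le x_0$ and $0$ for $x\ge2x_0$. From now on $\hat g$ stands for $\zeta\hat g+(1-\zeta)\bar g$, and $h_J$ stands for $\zeta h_J$. These tensors are defined on all of $M^\circ$. Norms and covariant derivatives refer to $\hat g(t)$, and we put
\[E_J=\partial_t(\hat g+h_J)+2\Ric(\hat g)-\Delta_Lh_J-\cQ(h_J).\]
We decrease $T_0$ so that $r\ge1$ at the points of the collar with $x\ge x_0$. Let $\rho=-(1-\chi(r))\,r$ on the collar and $\rho=0$ elsewhere. Given $\delta\in(0,1]$, let $w=e^{-\delta\rho}$ on the part of the collar over $\Sigma$, and $w=1$ elsewhere. The weight $w$ is bounded, and for fixed $t>0$ it tends to zero at $\Sigma$.

\begin{proposition}\label{approx}
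The family $\hat g$ extends smoothly to $M^\circ\times[0,T_0]$ with $\hat g(0)=g_0$. For $t>0$ the metric $\hat g(t)$ is complete, and
\begin{gather}
|\nabla^k\partial_t^l\Rm(\hat g)|+|\nabla^k\partial_t^{l+1}\hat g|\le K_{k,l}\,t^{-1-l-k/2},\label{geom}\\
t|\partial_t\rho|+\sqrt t\,|\nabla\rho|+t|\nabla^2\rho|\le K.\label{rho}
\end{gather}
For each $J$ there is $\delta\in(0,1]$ such that, for small $t$,
\begin{equation}\label{hE}
|\nabla^k\partial_t^lh_J|\le K_{k,l}\,t^{\frac12-l-\frac k2}w,\qquad|\nabla^k\partial_t^lE_J|\le K_{k,l}\,t^{\frac{J-1}2-l-\frac k2}w .
\end{equation}
On compact subsets of $M^\circ$, the tensors $h_J$ and $E_J$ vanish to infinite order at $t=0$.
\end{proposition}

\begin{proof}
On a compact subset of $\{0<x\le3x_0\}$, $r$ is comparable to $1/\tau$ for small $t$. Hence $x-\tau r$, $\theta^\mu-\bar\theta^\mu$ and $h_J$ vanish there to infinite order as $t\to0$, with all their derivatives. So does $\hat g-\bar g$. Since $\bar g$ is a Ricci flow, so does $E_J$. This gives the smooth extension, the last assertion, and all the estimates in the region $x\ge x_0$.

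In the region $x\le x_0$, Lemma \ref{frames}(3) gives \eqref{geom}. It also gives \eqref{rho}, since $v$ is bounded for $r\le1$. There $tE_J$ has components $\cE(h_J)$, so \eqref{hE} follows from \eqref{hJ} and Lemma \ref{frames}(2),(3). Finally, for $t>0$ the function $\rho$ is proper and has bounded gradient, so $\hat g(t)$ is complete.
\end{proof}

\section{Short Time Existence}

\subsection{A linear parabolic equation}

We use a version of the time-weighted H\"older spaces of \cite{Chow}, with the additional spatial weight $w$. Fix $\alpha\in(0,1)$. For $p\in M^\circ$ and $\sigma\in(0,T]$, identify $(T_pM,\hat g(\sigma))$ with $\R^n$ and consider the map
\[(z,t')\mapsto\big(\exp_p^{\hat g(\sigma)}(\sqrt\sigma\,z),\ \sigma t'\big).\]
For a symmetric $2$-tensor $u$, let $u_{p,\sigma}$ be the pullback of $\sigma^{-1}u$ under this map. By \eqref{geom} there is $c>0$ such that on $B_{2c}\times[\frac14,1]$ the map is a local diffeomorphism, and the metrics $\hat g_{p,\sigma}$ are uniformly positive definite with uniformly bounded derivatives of every order. No bound on the injectivity radius is needed for this. By \eqref{rho}, $w$ is comparable to $w(p,\sigma)$ on the image.

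For $k\in\{0,2\}$, let $\cC^k_\beta$ be the Banach space of symmetric $2$-tensors on $M^\circ\times(0,T]$ for which
\[\|u\|_{\cC^k_\beta}=\sup_{p,\sigma}\ \sigma^{-\beta}\,w(p,\sigma)^{-1}\,\|u_{p,\sigma}\|_{C^{k+\alpha,(k+\alpha)/2}(B_c\times[\frac12,1])}\]
is finite.

\begin{theorem}\label{linear}
There is $\beta_0\ge2$, independent of $\delta\in(0,1]$ and $T\le T_0$, with the following property. If $\beta>\beta_0$ and $tf\in\cC^0_\beta$, then the equation
\[(\partial_t-\Delta_L)u=f\qquad\text{on }M^\circ\times(0,T]\]
has exactly one solution $u\in\cC^2_\beta$. It satisfies $\|u\|_{\cC^2_\beta}\le K\|tf\|_{\cC^0_\beta}$, with $K$ independent of $T$.
\end{theorem}

\begin{proof}
\underline{Step 1}: barriers. By \eqref{geom} there is a constant $A$ such that any solution satisfies
\[(\partial_t-\Delta-A/t)|u|\le|f|\]
wherever $u\ne0$. By \eqref{rho} we can choose $\beta_0\ge2$, independently of $\delta$, so that for all $\beta\ge\beta_0$ both $B=t^\beta w$ and $B=t^\beta e^\rho$ satisfy
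\begin{equation}\label{barrier}
(\partial_t-\Delta-A/t)B\ge B/t .
\end{equation}

\noindent\underline{Step 2}: existence. Let $f_\varepsilon=\chi(t/\varepsilon-1)f$. Then $\|tf_\varepsilon\|_{\cC^0_\beta}\le K\|tf\|_{\cC^0_\beta}$. Solve the equation with right side $f_\varepsilon$ on the compact domain $\{x\ge1/i\}\times[\varepsilon,T]$, with zero initial and boundary values, and extend the solution by zero to $t\le\varepsilon$. The maximum principle and \eqref{barrier} give
\[|u|\le K\|tf\|_{\cC^0_\beta}\,t^\beta w\]
uniformly in $i$ and $\varepsilon$. The system has scalar principal part, so the interior Schauder estimates \cite[Chapters IV and VII]{Lad} apply. In each of the charts above they bound the $C^{2+\alpha,1+\alpha/2}$ norm of $u$ on $B_c\times[\frac12,1]$ by the sup norm of $u$ and the H\"older norm of $tf_\varepsilon$ on $B_{2c}\times[\frac14,1]$. Letting $i\to\infty$ and then $\varepsilon\to0$ along subsequences, we obtain a solution with the stated bound.

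\smallskip\noindent\underline{Step 3}: uniqueness. Suppose $f=0$. The quotient $|u|/(t^{\beta_0}e^\rho)$ tends to zero as $t\to0$ and as $\rho\to\infty$. If $u\not\equiv0$, it therefore attains a positive maximum. This contradicts \eqref{barrier}.
\end{proof}

\subsection{The Ricci-DeTurck flow}

We fix $\beta=\beta_0+1$, then an integer $J\ge2\beta$, and then $\delta$ as in Proposition \ref{approx}.

\begin{theorem}\label{rdt}
For small $T>0$ there is a family of metrics $\tilde g=\hat g+h$, smooth on $M^\circ\times[0,T]$, such that
\[\partial_t\tilde g=-2\Ric(\tilde g)+\mathcal L_W\tilde g,\qquad\tilde g(0)=g_0,\]
where $W$ is the DeTurck vector field of $\tilde g$ with respect to $\hat g$. Moreover $|h|\le\frac12$ and
\begin{equation}\label{hest}
|h|+\sqrt t\,|\nabla h|+t|\nabla^2h|\le K\sqrt t\,w .
\end{equation}
\end{theorem}

\begin{proof}
We look for $h=h_J+u$. By \eqref{deturck} the equation reads
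\begin{equation}\label{ueq}
(\partial_t-\Delta_L)u=\mathcal F(u):=-E_J+\cQ(h_J+u)-\cQ(h_J).
\end{equation}
By \eqref{hE} and the choice of $J$, $\|tE_J\|_{\cC^0_\beta}\le K\sqrt T$.

Let $u_1,u_2$ lie in the closed unit ball of $\cC^2_\beta$. In each chart, $(h_J+u_i)_{p,\sigma}$ has $C^{2+\alpha,1+\alpha/2}$ norm at most $K\sqrt\sigma$. In these charts $t\cQ$ is a smooth function of $h$ and its first two spatial derivatives, with uniform bounds, and it vanishes to second order at $h=0$. Hence
\[\|t\mathcal F(u_1)-t\mathcal F(u_2)\|_{\cC^0_\beta}\le K\sqrt T\,\|u_1-u_2\|_{\cC^2_\beta}.\]
By Theorem \ref{linear}, for small $T$ the map $u\mapsto(\partial_t-\Delta_L)^{-1}\mathcal F(u)$ is a contraction of the unit ball into itself. Its fixed point solves \eqref{ueq}. Then \eqref{hest} follows from \eqref{hE}, and $|h|\le\frac12$ if $T$ is small.

It remains to prove smoothness. On a compact subset of $M^\circ$, extend $\hat g$ smoothly to small negative times, and extend $h_J$, $E_J$ and $u$ by zero. The extensions of $h_J$ and $E_J$ are smooth by Proposition \ref{approx}. The extension of $u$ is of class $C^{2+\alpha,1+\alpha/2}$, because $\beta>2$. It still solves \eqref{ueq}, which is a quasilinear parabolic system with smooth coefficients and scalar principal part $\partial_t-\tilde g^{ij}\nabla_i\nabla_j$. Interior regularity shows that $u$ is smooth, also across $t=0$.
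\end{proof}

\subsection{The Ricci flow}

The vector field $W$ of Theorem \ref{rdt} is smooth on $M^\circ\times[0,T]$. By \eqref{hest},
\begin{equation}\label{West}
|W|\le Kw,\qquad|\nabla W|\le Kt^{-1/2}w .
\end{equation}
As in \cite{Chow}, what matters is that $t^{-1/2}$ is integrable at $t=0$.

\begin{proposition}\label{gauge}
The equation $\partial_t\psi_t=-W(\psi_t,t)$ with $\psi_0=\mathrm{id}$ defines a smooth family of diffeomorphisms $\psi_t$ of $M^\circ$, $t\in[0,T]$. Each $\psi_t$ extends continuously to $\Sigma$ by the identity. Moreover,
\begin{equation}\label{small}
\int_0^T t^{-1/2}\,w(\psi_t(p),t)\,dt\to0\qquad\text{as }p\to\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
In the region $x\le x_0$ we have $|dr|\le Kt^{-1/2}$ and $d\log x=dr/2v+d_y\log s$. The last term vanishes over $S$. Over $\Sigma$ it is bounded with respect to $\hat g$: for $r\le0$ its $\gamma$-norm is $O(1+|r|)$ by \eqref{s}, and passing to $\hat g$ gains a factor $e^{-\omega_1\phi}$. So along an integral curve in this region, \eqref{Dt} and \eqref{West} give
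\begin{equation}\label{traj}
\Big|\frac{dr}{dt}+\frac vt\Big|\le Kt^{-1/2},\qquad\Big|\frac{d}{dt}\log x\Big|\le K\Big(1+\frac{t^{-1/2}}v\Big)w .
\end{equation}

An integral curve starting at $t=0$ exists for a short time, because $W$ is smooth. After that time, the first inequality keeps $r$ bounded below, so the curve exists on $[0,T]$.

Next follow an integral curve backward from a point $(q,t_1)$ with $t_1>0$. Since $v>0$, we have $dr/dt\le Kt^{-1/2}$. So $r$ stays bounded below for $t\le t_1$ whenever the curve lies in $\{x\le x_0\}$. Then $v$ is bounded away from zero along the curve, and the second inequality bounds $\log x$ from below. The curve thus remains in a compact subset of $M^\circ$ and reaches $t=0$. This shows that each $\psi_t$ is a diffeomorphism of $M^\circ$.

Over $\Sigma$ we have $\inf v>0$, so $x(\psi_t(p))\le Kx(p)$ for $p$ near $\Sigma$. Hence $w(\psi_t(p),t)\to0$ as $p\to\Sigma$ for each $t>0$, and \eqref{small} follows by dominated convergence. The projection of the curve to $\Sigma$ has $\gamma$-speed at most $Kw$, so its length tends to zero by \eqref{small}. This gives the continuous extension.
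\end{proof}

\section{Proof of the Main Theorems}

For an admissible $\omega$, let $\tilde g$ and $\psi_t$ be given by Theorem \ref{rdt} and Proposition \ref{gauge}, and put
\[g(t)=\psi_t^*\tilde g(t).\]

\begin{proof}[Proof of Main Theorem \ref{m1}]
Take the admissible field $\omega=m^{-1/2}I$; the argument is the same for any other. The family $g(t)$ is smooth on $M^\circ\times[0,T]$, satisfies $g(0)=g_0$, and
\[\partial_tg=\psi_t^*(\partial_t\tilde g-\mathcal L_W\tilde g)=-2\Ric(g).\]
For $t>0$, $g(t)$ is isometric to $\tilde g(t)\ge\frac12\hat g(t)$, so it is complete. The bound $|\Rm|\le K/t$ follows from \eqref{geom} and \eqref{hest}. Over $S$ and for $r\le0$, the volume form of $\hat g(t)$ is $t\,a\,dr$ times a fixed volume form on $S$, and $a$ is integrable at $-\infty$. So the volume is finite if $\Sigma=\emptyset$.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m3}]
Fix $t>0$ and let $p\to y\in\Sigma$. By Proposition \ref{gauge}, $\psi_t(p)\to y$, so at $\psi_t(p)$ we have $r\to-\infty$ and $w\to0$. By \eqref{hest}, the curvature tensors of $\tilde g(t)$ and $\hat g(t)$ there differ by $o(1)$. As in the proof of Lemma \ref{error}, the components of $t\Rm(\hat g)$ differ from those of the frozen model by exponentially decaying terms. Since $\xi\to0$ and $\kappa^2\to\frac12$, \eqref{curv} gives
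\[K_{0i}\to-\tfrac12\omega_i(y)^2,\qquad K_{ij}\to-\tfrac12\omega_i(y)\omega_j(y).\]
The scalar curvature is twice the sum of the eigenvalues, and $\sum\omega_i^2=1$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m2}]
Take $\omega=m^{-1/2}I$. The statement on sectional curvatures is a case of Main Theorem \ref{m3}. We work over $\Sigma$, in the region $x\le x_0$. Here $v$ and $s$ do not depend on $y$, and
\[\theta^0=\varrho_0\,\frac{dx}x,\qquad\theta^i=\varrho_1\,\frac{\bar\theta^i}x,\qquad\text{where}\quad\varrho_0=2\tau v,\quad\varrho_1=\tau s\,e^{\phi/\sqrt m}.\]
As $r\to-\infty$ we have $2v\to\sqrt{2m}$. The derivative of $\log s+\phi/\sqrt m$ is $1/2v-\kappa/\sqrt m$, which decays exponentially. So $s^2e^{2\phi/\sqrt m}$ converges to a constant $c_n>0$. Put
\[g_H=x^{-2}(2m\,dx^2+c_n\gamma).\]
By \eqref{G} and \eqref{hest}, for fixed $t>0$ we have $|\tilde g(t)-tg_H|_{g_H}\to0$ at $\Sigma$. It remains to show that $|\psi_t^*g_H-g_H|_{g_H}\to0$ at $\Sigma$.

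Write $W=W^\mu e_\mu$. By \eqref{West} and Lemma \ref{frames}(3), $|W^\mu|\le Kw$ and $|e_\nu(W^\mu)|\le Kt^{-1/2}w$. The functions $\varrho_0$ and $\varrho_1$ are both comparable to $\tau+x$. Moreover $x\partial_x\log\varrho_0=2v'$ and $x\partial_x\log\varrho_1=1-2v\kappa/\sqrt m$ are bounded. In the frame $x\partial_x,\ x\bar e_i$, the components of $W$ are $W^0/\varrho_0$ and $W^i/\varrho_1$. These components, and their derivatives along this frame, are therefore bounded by $Kt^{-1/2}w$. The frame has bounded structure functions, and $g_H$ has constant coefficients in it. Hence
\[|\mathcal L_Wg_H|_{g_H}\le Kt^{-1/2}w .\]
Integrating along the curve $t\mapsto\psi_t(p)$ gives $e^{-\varepsilon}g_H\le\psi_t^*g_H\le e^{\varepsilon}g_H$ at $p$, where $\varepsilon$ is $K$ times the integral in \eqref{small}. This integral tends to zero as $p\to\Sigma$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{m4}]
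Choose a unit vector field on a small ball in $\Sigma$, and let $\Pi$ be the orthogonal projection onto it. Let $\varphi:\Sigma\to[0,1]$ be a smooth function supported in this ball, with maximum $1$. For $\varepsilon\in[0,1)$ the field
\[\omega_\varepsilon=\frac{I+\varepsilon\varphi\Pi}{|I+\varepsilon\varphi\Pi|}\]
is admissible. With $z=\varepsilon\varphi$ we have
\[(\tr\omega_\varepsilon)^2=m-\frac{(m-1)z^2}{m+2z+z^2},\]
which is strictly decreasing in $z\ge0$ because $m\ge2$.

Let $g_\varepsilon(t)$ be the flow of Main Theorem \ref{m3} for $\omega_\varepsilon$. For $t>0$, the upper limit at infinity of its scalar curvature is
\[-\frac1{2t}\Big(n-\frac{(m-1)\varepsilon^2}{m+2\varepsilon+\varepsilon^2}\Big).\]
This number is an isometry invariant of $(M^\circ,g_\varepsilon(t))$, and it is strictly increasing in $\varepsilon$. So no two of these flows are isometric at a positive time. Each of them exists on some interval $[0,1/i]$ with $i\in\mathbb N$. Hence uncountably many exist on a common interval $[0,T]$.
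\end{proof}

\begin{thebibliography}{99}

\bibitem{Bah} E.~Bahuaud, \emph{Ricci flow of conformally compact metrics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).

\bibitem{BM} J.~Bernstein and T.~Mettler, \emph{Two-dimensional gradient Ricci solitons revisited}, Int. Math. Res. Not. (2015).

\bibitem{CZ} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem{Chow} T.-K.~A.~Chow, \emph{Ricci flow on manifolds with boundary with arbitrary initial metric}, J. Reine Angew. Math. \textbf{783} (2022).

\bibitem{GLS} H.~Ge, A.~Lin and L.~Shen, \emph{The K\"ahler-Ricci flow on pseudoconvex domains}, Math. Res. Lett. \textbf{26} (2019).

\bibitem{Gian} P.~Gianniotis, \emph{The Ricci flow on manifolds with boundary}, J. Differential Geom. \textbf{104} (2016).

\bibitem{GS} P.~Gianniotis and F.~Schulze, \emph{Ricci flow from spaces with isolated conical singularities}, Geom. Topol. \textbf{22} (2018).

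\bibitem{GT} G.~Giesen and P.~M.~Topping, \emph{Existence of Ricci flows of incomplete surfaces}, Comm. Partial Differential Equations \textbf{36} (2011).

\bibitem{GL} C.~R.~Graham and J.~M.~Lee, \emph{Einstein metrics with prescribed conformal infinity on the ball}, Adv. Math. \textbf{87} (1991).

\bibitem{Ham} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Hoc} R.~Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HLT} S.~Huang, M.-C.~Lee and L.-F.~Tam, \emph{Instantaneously complete Chern-Ricci flow and K\"ahler-Einstein metrics}, Calc. Var. Partial Differential Equations \textbf{58} (2019).

\bibitem{HP} S.~Huang and Z.~Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

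\bibitem{Lad} O.~A.~Lady\v{z}enskaja, V.~A.~Solonnikov and N.~N.~Ural'ceva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{Lau} J.~Lauret, \emph{Ricci soliton solvmanifolds}, J. Reine Angew. Math. \textbf{650} (2011).

\bibitem{Lav} L.~Lavoyer, \emph{Ricci flow from spaces with edge type conical singularities}, preprint, 2023.

\bibitem{Lee} M.-C.~Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, preprint, 2025.

\bibitem{LMPS} J.~Lira, R.~Mazzeo, A.~Pluda and M.~S\'aez, \emph{Short-time existence for the network flow}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{PT} L.~T.~Peachey and P.~M.~Topping, \emph{All two-dimensional expanding Ricci solitons}, J. Lond. Math. Soc. (2025).

\bibitem{Pul} A.~Pulemotov, \emph{Quasilinear parabolic equations and the Ricci flow on manifolds with boundary}, J. Reine Angew. Math. \textbf{683} (2013).

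\bibitem{Sch1} M.~B.~Schulz, \emph{Unconditional existence of conformally hyperbolic Yamabe flows}, Anal. PDE \textbf{13} (2020).

\bibitem{Sch2} M.~B.~Schulz, \emph{Incomplete Yamabe flows and removable singularities}, J. Funct. Anal. \textbf{278} (2020).

\bibitem{Sh} Y.~Shen, \emph{On Ricci deformation of a Riemannian metric on manifold with boundary}, Pacific J. Math. \textbf{173} (1996).

\bibitem{Shi} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem{ST} M.~Simon and P.~M.~Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021).

\bibitem{Tho} A.~Thompson, \emph{Inhomogeneous deformations of Einstein solvmanifolds}, J. Lond. Math. Soc. (2024).

\bibitem{Top10} P.~M.~Topping, \emph{Ricci flow compactness via pseudolocality, and flows with incomplete initial metrics}, J. Eur. Math. Soc. \textbf{12} (2010).

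\bibitem{ICM} P.~M.~Topping, \emph{Ricci flows with unbounded curvature}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem{Top15} P.~M.~Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015).

\end{thebibliography}

\end{document}
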